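\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\Scal}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\par\smallskip}

\begin{document}

\title[Scalar Curvature and Optimal Transport]{Positive Scalar Curvature Obstructions via Optimal Transport}
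\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C21; Secondary 53C23, 49Q22}

\begin{abstract}
We give a short proof, in every dimension and with no spin hypothesis, that overtorical and enlargeable manifolds carry no metric of positive scalar curvature. We also prove the weighted cubical width inequality of Bi--Zhu over enlargeable bases, with the sharp constant in all dimensions. The argument uses no minimal hypersurfaces, no induction on dimension and no Dirac operator. A map of nonzero degree is perturbed by finitely many convex potentials, and the arithmetic--geometric mean inequality is applied at a single point.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture attributed to Geroch asserts that no Riemannian metric on \(\mathbb T^n\) has positive scalar curvature. It was settled with stable minimal hypersurfaces by Schoen--Yau \cite{SY79} up to dimension seven, and with the Dirac operator by Gromov--Lawson \cite{GL} in general. The second method requires a spin structure. It therefore does not reach all \emph{overtorical} manifolds \cite{Gromov18}, that is, all closed oriented \(n\)-manifolds that map to \(\mathbb T^n\) with nonzero degree.

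The purpose of this paper is to give a direct proof of the following theorem, which is \cite[Theorem~A]{BZ}.

\begin{theoremA}
The scalar curvature of a closed oriented overtorical Riemannian manifold cannot be positive everywhere.
\end{theoremA}

The theorem covers every connected sum \(\mathbb T^n\# M\) with \(M\) closed and oriented. This is the case needed in Lohkamp's reduction \cite{Lohkamp99} of the positive mass theorem.

All earlier proofs known to us descend through minimal hypersurfaces or \(\mu\)-bubbles. Their main difficulty is the singular set that can appear in dimension eight and above. Schoen--Yau \cite{SY22} and Lohkamp \cite{Lohkamp23} gave two treatments of it, and Cecchini--Schick \cite{CS} applied the first to enlargeable manifolds. Following work on the positive mass theorem \cite{HSY,BHHSZ,BW}, Bi--Zhu \cite{BZ} remove the singular set by a conformal blow-up, built from Green functions and packing estimates. Wang--Wang--Xie--Zhu \cite{WWXZ} use a related blow-up to prove Llarull's theorem for nonspin manifolds. The shortest descent we know is that of Bi \cite{Bi}, which adapts \cite{OAIwidth}. It blows up the prescribed mean curvature, using a stratification of the singular set and Hardy inequalities near it. The rational inessentiality theorem of \cite{OAIiness} contains Theorem~A, but its last step relies on \cite{CS}, and hence on \cite{SY22}.

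Our approach starts from a different feature of positive scalar curvature: small balls violate the Euclidean isoperimetric inequality. That inequality has a well-known proof by mass transport, which works for domains in \(\R^n\). We carry out this proof in the \emph{target} of a proper map \(h\) from an \(n\)-manifold to \(\R^n\), for many small balls at once.

More precisely, we replace the balls by bump functions \(\chi_i\). Given convex functions \(\varphi_i\) on \(\R^n\), define a new map \(s\) implicitly by
\[
   s+\sum_i\chi_i\,\nabla\varphi_i(s)=h .
\]
This map is locally Lipschitz and lies at bounded distance from \(h\). We choose the \(\varphi_i\) so that \(\varphi_i\) is a transport potential between the image under \(s\) of the \(i\)-th bump and a fixed density on \(\R^n\). If \(h\) has nonzero degree, then \(s\) has a point with invertible differential over almost every value. At such a point we differentiate the equation, and the Jacobian inequalities of all the potentials combine into one pointwise inequality. For concentrated bumps, it is an upper bound for the scalar curvature. No regularity theory is needed, because convex functions are twice differentiable almost everywhere.

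The argument also gives sharp quantitative statements. We use the weighted scalar curvature of \cite{BZ}. On an \(n\)-manifold, for \(\lambda<1/n\) and a smooth function \(f\), it is
\[
   \Scal_f^{n,\lambda}(g)=R_g+2\Delta_gf-\frac{1-(n-1)\lambda}{1-n\lambda}\,|df|_g^2 .
\]
At \(\lambda=1/n\) the weight is required to be constant, and \(\Scal_f^{n,1/n}(g)=R_g\). A complete oriented Riemannian manifold \(Y^r\) is \emph{enlargeable} if, for each \(\varepsilon>0\), some Riemannian cover of \(Y\) has a smooth \(\varepsilon\)-Lipschitz map to the unit sphere \(S^r\) that has nonzero degree and is constant off a compact set. Put \(I=[-1,1]\).

\begin{theoremB}
Let \(Y^r\) be a point or an enlargeable manifold, let \(k\ge0\), and let \((X^n,g)\) be a complete oriented Riemannian manifold with boundary, of dimension \(n=r+k\ge1\). Suppose that
\[
   F=(F_Y,\tau_1,\ldots,\tau_k):(X,\partial X)\to(Y\times I^k,Y\times\partial I^k)
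\]
is a proper continuous map of nonzero degree, and that \(F_Y\) is Lipschitz. Write \(B_i^\pm=\{\tau_i=\pm1\}\) and \(d_i=\dist_g(B_i^-,B_i^+)\). If \(\lambda\le1/n\) and \(\Scal_f^{n,\lambda}(g)\ge\sigma\) on the interior \(X^\circ\), then
\[
   \sigma\le4\pi^2(1-\lambda)\sum_{i=1}^kd_i^{-2}.
\]
In particular, \(\sigma\le0\) when \(k=0\).
\end{theoremB}

This contains \cite[Theorem~B]{BZ}, where \(\lambda\le1/n\) is allowed for \(n\le13\) and the stronger condition \(\lambda\le(51-2n)/(23n+26)\) is imposed for \(n\ge14\). When \(Y\) is a point and \(f=0\), it is Gromov's cube inequality \cite{Gromov19}, proved for spin manifolds in \cite{WXY}. For \(Y\) a point, the whole range of \(\lambda\) and the optimality of the constant were obtained by Bi \cite{Bi}.

Both theorems follow from one inequality for maps to Euclidean space. Let \(|A|_1\) denote the trace norm of a linear map \(A\), the sum of its singular values.

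\begin{theoremC}
Let \(U\) be a precompact open subset of an oriented Riemannian \(n\)-manifold without boundary, \(n\ge2\). If \(h:U\to\R^n\) is a proper locally Lipschitz map of nonzero degree, then
\[
   \essinf_U\Bigl(R_g+\frac n{n-1}|h|^2-2|dh|_1\Bigr)\le0 .
\]
\end{theoremC}

The expression vanishes identically when \(U\) is the unit sphere minus a point and \(h\) is \(n-1\) times the stereographic projection.

\begin{remark}
The form of Theorem~C comes from earlier work. Potentials that blow up at the boundary are central to \(\mu\)-bubbles \cite{Gromov19}, vector-valued ones occur in \cite{WXY,Bi}, and a trace norm comparison is the basic statement in \cite{WWXZ}. The transport proof of the isoperimetric inequality is due to Knothe \cite{Knothe} and Gromov \cite{MS}. Convex potentials, the variation of the dual functional, and the Jacobian at points of second differentiability come from Brenier \cite{Brenier}, Gangbo \cite{Gangbo} and McCann \cite{McCann}. Our bump profile is one that appears in the transport proof of the Sobolev and Gagliardo--Nirenberg inequalities \cite{CNV}, and we expand it in the manner of Aubin \cite{Aubin}. Defining a map by pointwise convex minimization recalls the barycenter method \cite{BCG}, and studying scalar curvature through small balls is the viewpoint described in \cite{Guth}. What we believe to be new is the coupling of the potentials through \(s\) in Proposition~\ref{prop:transport}, and its use for scalar curvature.
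\end{remark}

\begin{remark}
The two-systole estimate and the results on singular spaces in \cite{BZ} are not reproved here.
\end{remark}

In Section~\ref{sec:weighted} we remove the weight by a conformal change and dispose of dimension one. Section~\ref{sec:transport} constructs the potentials, without reference to curvature. Section~\ref{sec:degree} chooses the bump functions and proves Theorem~C. Theorems~A and~B are deduced in Section~\ref{sec:cube}.

\section{Weighted scalar curvature}\label{sec:weighted}

In Sections~\ref{sec:weighted}--\ref{sec:degree}, \(U\) is a precompact open subset of an oriented Riemannian \(n\)-manifold without boundary, \(f\) is smooth on that manifold, and \(h:U\to\R^n\) is proper, locally Lipschitz and of nonzero degree. For \(\lambda\le1/n\) with \(\lambda<1\), put
\[
   V_\lambda(g,f,h)=\Scal_f^{n,\lambda}(g)+\frac{|h|^2}{1-\lambda}-2|dh|_1 .
\]
This function is defined almost everywhere. The expression in Theorem~C is \(V_{1/n}(g,0,h)\).

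The trace norm is a norm, and \(|v\otimes\alpha|_1=|v||\alpha|\). For a linear map \(A:T_xU\to\R^n\), the singular value decomposition gives
\begin{equation}\label{eq:trace}
   n|\det A|^{1/n}\le|A|_1=\max_O\tr(AO),
\end{equation}
where \(O\) runs over the linear isometries \(\R^n\to T_xU\).

\subsection{Conformal changes}

\begin{lemma}\label{lem:conformal}
Let \(n\ge2\) and \(\lambda<1/n\). Set \(\psi=f/(n-1)\), \(\widehat g=e^{-2\psi}g\) and \(\widehat h=e^{\psi}h\). Then
\[
   V_{1/n}(\widehat g,0,\widehat h)\ge e^{2\psi}\,V_\lambda(g,f,h).
\]
\end{lemma}

\begin{proof}
Put \(\alpha=\frac{1-\lambda}{(n-1)(1-n\lambda)}>0\). The conformal law for scalar curvature reads
\[
   e^{-2\psi}R_{\widehat g}=R_g+2\Delta_gf-\frac{n-2}{n-1}|df|^2=\Scal_f^{n,\lambda}(g)+\alpha|df|^2 .
\]
Moreover,
\[
   2e^{-2\psi}|d\widehat h|_{1,\widehat g}=2|dh+h\otimes d\psi|_1
   \le2|dh|_1+\alpha|df|^2+\frac{|h|^2}{(n-1)^2\alpha}.
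\]
It remains to note that \(\frac n{n-1}-\frac1{(n-1)^2\alpha}=\frac1{1-\lambda}\).
\end{proof}

\subsection{Dimension one}

\begin{lemma}\label{lem:one}
If \(n=1\) and \(\lambda<1\), then \(\essinf_UV_\lambda(g,f,h)\le0\).
\end{lemma}

\begin{proof}
Some component of \(U\) is an interval along which \(h\) runs from \(-\infty\) to \(+\infty\). Parametrize it by arclength in this direction. Since \(f'\) is bounded, the locally Lipschitz function \(v=f'-h\) runs from \(+\infty\) to \(-\infty\). Hence, for each \(\delta>0\), we have \(|v|<\delta\) and \(v'<0\) on a set of positive measure. On this set,
\[
   V_\lambda=2f''-2|h'|+\frac{h^2-(f')^2}{1-\lambda}\le\frac{\delta\,(2\sup|f'|+\delta)}{1-\lambda}.\qedhere
\]
\end{proof}

\section{Transport potentials}\label{sec:transport}

\subsection{Classical facts}

For a convex function \(\varphi:\R^n\to\R\), let \(\varphi^*(T)=\sup_y\,(T\cdot y-\varphi(y))\) be its Legendre transform and \(\partial\varphi\) its subdifferential. Thus \(T\in\partial\varphi(y)\) exactly when the supremum is attained at \(y\). Besides elementary convexity, we use three facts.

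\begin{enumerate}
\item[(F1)] \emph{Rademacher's theorem and the area formula} \cite[Chapter~3]{EG}. A locally Lipschitz map \(s:U\to\R^n\) is differentiable almost everywhere. The images under \(s\) of null sets and of \(\{\det ds=0\}\) are null.
\item[(F2)] \emph{Alexandrov's theorem} \cite[Theorem~14.25]{Villani}. Let \(\varphi:\R^n\to\R\) be convex. For almost every \(y\) there are a vector \(T\) and a symmetric matrix \(Q\ge0\) such that
\[
   \sup_{T'\in\partial\varphi(y')}|T'-T-Q(y'-y)|=o(|y'-y|)\qquad\text{as }y'\to y,
\]
and \(\partial\varphi(y)=\{T\}\).
\item[(F3)] \emph{Minkowski's determinant inequality.} For symmetric \(n\times n\) matrices \(P,Q\ge0\), one has \(\det(P+Q)^{1/n}\ge(\det P)^{1/n}+(\det Q)^{1/n}\).
\end{enumerate}

\subsection{The pointwise inequality}

\begin{proposition}\label{prop:transport}
Let \(\gamma\) be a positive continuous probability density on \(\R^n\). Let \(\chi_1,\ldots,\chi_q\) be bounded positive smooth functions on \(U\), and let \(a_i>\int_U\chi_i\,d\mu_g\). Fix \(\delta\in(0,1)\) and a null set \(\mathcal N\subset U\). Then there are a point \(x\in U\setminus\mathcal N\), at which \(h\) is differentiable, and vectors \(T_1,\ldots,T_q\in\R^n\) such that, at \(x\),
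\begin{gather}
   \Bigl|h-\sum_i\chi_iT_i\Bigr|<\delta,\label{eq:mean}\\
   n\sum_i\chi_i\Bigl(\frac{\chi_i}{a_i\gamma(T_i)}\Bigr)^{1/n}\le\Bigl|dh-\sum_iT_i\otimes d\chi_i\Bigr|_1 .\label{eq:main}
\end{gather}
\end{proposition}

\begin{proof}
Write \(\gamma(A)=\int_A\gamma\,dT\). Choose a closed ball \(\B=\{|T|\le b\}\) so large that \(a_i\gamma(\B)\ge\int_U\chi_i\,d\mu_g\) for all \(i\). Set
\[
   \ell=b\,\sup_U\sum_i\chi_i,\qquad
   \Omega=\{|h|\le\ell+2\},\qquad
   m_i=\frac1{\gamma(\B)}\int_\Omega\chi_i\,d\mu_g\le a_i .
\]
The set \(\Omega\) is compact. Let \(\mathcal C\) be the class of convex \(b\)-Lipschitz functions on \(\R^n\). For \(\varphi\in\mathcal C\) we have \(\partial\varphi(y)\subset\B\), and therefore \(\varphi(y)=\sup_{T\in\B}\,(T\cdot y-\varphi^*(T))\).

\step{Step 1: The perturbed map.}

Given \(\varphi_1,\ldots,\varphi_q\in\mathcal C\) and \(x\in U\), consider
\[
   W_x(y)=\tfrac12|y-h(x)|^2+\sum_i\chi_i(x)\varphi_i(y),\qquad y\in\R^n .
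\]
It has a unique minimum point \(s(x)\), and \(W_x(y)\ge W_x(s(x))+\frac12|y-s(x)|^2\). The first-order condition is
\begin{equation}\label{eq:implicit}
   h(x)-s(x)\in\sum_i\chi_i(x)\,\partial\varphi_i(s(x)).
\end{equation}
In particular, \(|s-h|\le\ell\).

The function \(W_x-W_{x'}\) is Lipschitz in \(y\), with constant
\[
   \Lambda=|h(x)-h(x')|+b\sum_i|\chi_i(x)-\chi_i(x')| .
\]
Adding the minimum inequalities for \(x\) and \(x'\) gives
\[
   |s(x)-s(x')|^2\le(W_x-W_{x'})(s(x'))-(W_x-W_{x'})(s(x))\le\Lambda\,|s(x)-s(x')| .
\]
So \(s\) is locally Lipschitz. Since \(s-h\) is bounded, the linear homotopy from \(h\) to \(s\) is proper. Hence \(s\) has nonzero degree and is surjective.

\step{Step 2: Choice of the potentials.}

We minimize, over \(\mathcal C^q\), the functional
\[
   \mathcal E(\varphi_1,\ldots,\varphi_q)=\int_\Omega\min_yW_x(y)\,d\mu_g(x)+\sum_im_i\int_{\B}\varphi_i^*\,\gamma\,dT .
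\]
By the choice of \(m_i\), adding a constant to \(\varphi_i\) does not change \(\mathcal E\). So we may impose \(\varphi_i(0)=0\), which gives \(\varphi_i^*\ge0\). The normalized class is compact for locally uniform convergence, by Arzel\`a--Ascoli. The first term of \(\mathcal E\) is continuous, because the minimum points for \(x\in\Omega\) lie in a fixed ball. The second is lower semicontinuous, by Fatou's lemma. Finally, \(\mathcal E\) is finite when every \(\varphi_i\) equals \(b|\cdot|\). Thus a minimizer exists. Fix one, and let \(s\) be the associated map.

We claim that, for each \(i\) and each closed ball \(A\subset\R^n\),
\begin{equation}\label{eq:mass}
   \int_{\Omega\cap s^{-1}(A)}\chi_i\,d\mu_g\le m_i\,\gamma\bigl(\partial\varphi_i(A)\bigr).
\end{equation}
Write \(\varphi=\varphi_i\). For \(t>0\), define
\begin{align*}
   A_t&=\Bigl\{T\in\B:\ \varphi^*(T)<t+\max_{y\in A}\,(T\cdot y-\varphi(y))\Bigr\},\\
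   \widetilde\varphi(y)&=\sup_{T\in\B}\bigl(T\cdot y-\varphi^*(T)-t\mathbf 1_{A_t}(T)\bigr).
\end{align*}
Then \(\varphi-t\le\widetilde\varphi\le\varphi\) and \(\widetilde\varphi\in\mathcal C\). Also \(\widetilde\varphi^*\le\varphi^*+t\mathbf 1_{A_t}\) on \(\B\). If \(y\in A\), every term in the supremum is at most \(\varphi(y)-t\). This is clear for \(T\in A_t\), and it follows from the definition of \(A_t\) for \(T\notin A_t\). Hence \(\widetilde\varphi\le\varphi-t\mathbf 1_A\).

Replace \(\varphi_i\) by \(\widetilde\varphi\) in \(\mathcal E\), and bound the new minimum over \(y\) from above by the value at \(s(x)\). Minimality yields
\[
   0\le-t\int_{\Omega\cap s^{-1}(A)}\chi_i\,d\mu_g+t\,m_i\,\gamma(A_t).
\]
As \(t\downarrow0\), the sets \(A_t\) decrease to \(\partial\varphi(A)\). This proves \eqref{eq:mass}.

\step{Step 3: The Jacobian inequality.}

By (F1) and (F2), we can choose \(y\in\R^n\) with \(|y|<\delta\) and with the following two properties. First, (F2) holds at \(y\) for each \(\varphi_i\); call the corresponding data \(T_i\) and \(Q_i\). Second, every point of \(s^{-1}(y)\) lies outside \(\mathcal N\), and at every such point \(h\) and \(s\) are differentiable and \(ds\) is invertible.

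Since \(s\) is surjective, there is a point \(x\) with \(s(x)=y\). It lies in the interior of \(\Omega\), because \(|h(x)|<\ell+1\). By \eqref{eq:implicit}, \(h(x)-\sum_i\chi_i(x)T_i=y\), which gives \eqref{eq:mean}.

Put \(J=|\det ds(x)|>0\), and apply \eqref{eq:mass} to the ball \(A\) of radius \(\rho\) about \(y\), with \(\rho\to0\). In normal coordinates at \(x\), the set \(\Omega\cap s^{-1}(A)\) contains the ellipsoid \(\{v:|ds(v)|\le(1-o(1))\rho\}\). So the left side of \eqref{eq:mass} is at least \((\chi_i(x)/J-o(1))|A|\). By (F2), the set \(\partial\varphi_i(A)\) lies within distance \(o(\rho)\) of \(T_i+Q_i(A-y)\). So the right side is at most \(a_i(\gamma(T_i)\det Q_i+o(1))|A|\). We conclude that
\begin{equation}\label{eq:jacobian}
   J\det Q_i\ge\frac{\chi_i(x)}{a_i\gamma(T_i)} .
\end{equation}

\step{Step 4: Differentiating the implicit equation.}

For \(x'\) near \(x\), \eqref{eq:implicit} gives \(h(x')-s(x')=\sum_i\chi_i(x')T_i'\) with \(T_i'\in\partial\varphi_i(s(x'))\). Since \(s\) is Lipschitz near \(x\), (F2) gives
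\[
   T_i'=T_i+Q_i\bigl(s(x')-y\bigr)+o\bigl(\dist(x,x')\bigr).
\]
Comparing first-order terms, we find at \(x\)
\[
   dh-\sum_iT_i\otimes d\chi_i=\Bigl(\mathrm{Id}+\sum_i\chi_iQ_i\Bigr)ds .
\]
By \eqref{eq:trace} and (F3), the trace norm of the right side is at least
\[
   nJ^{1/n}\det\Bigl(\mathrm{Id}+\sum_i\chi_iQ_i\Bigr)^{1/n}\ge n\sum_i\chi_i\,(J\det Q_i)^{1/n}.
\]
Now \eqref{eq:main} follows from \eqref{eq:jacobian}.
\end{proof}

\section{The degree inequality}\label{sec:degree}

Let \(n\ge2\). Enclose \(\overline U\) in the interior of a compact smooth domain, take the double, and give it a metric that agrees with \(g\) near \(\overline U\). In this way we regard \(U\) as an open subset of a closed Riemannian manifold \((M,g)\). We write \(R=R_g\) and \(dp=d\mu_g(p)\).

\subsection{The bump functions}

Fix a real number \(N>n\), and put
\[
   \gamma(z)=c\,(1+|z|^2)^{-N},\qquad\beta=\frac1{2N-n-2}>0,
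\]
where \(c\) is chosen so that \(\int_{\R^n}\gamma=1\). Fix a small \(r_0>0\) and a smooth symmetric function \(D\) on \(M\times M\) that equals \(\dist^2\) where \(\dist<r_0\) and is positive off the diagonal. For \(\varepsilon>0\), define
\[
   u(p,x)=1+\varepsilon^{-2}D(p,x),\qquad K(p,x)=c\,\varepsilon^{-n}u(p,x)^{-N}.
\]
Gradients are always taken in \(x\). All error terms refer to \(\varepsilon\to0\) and are uniform on \(M\).

\begin{lemma}\label{lem:moments}
We have
\begin{align}
   \int_MK\,dp&=1-\frac{\beta\varepsilon^2}6R(x)+o(\varepsilon^2),\label{eq:m0}\\
   \int_M\frac Ku\,dp&=1-\frac n{2N}-\frac{\varepsilon^2}{12N}R(x)+o(\varepsilon^2),\label{eq:m1}\\
   \int_MKu\,dp&=(2N-2)\beta+o(1),\label{eq:m2}\\
   \int_MK\,\nabla u\,dp&=o(1),\qquad\int_MK\,|\nabla u|\,dp=O(\varepsilon^{-1}).\label{eq:m3}
\end{align}
\end{lemma}

\begin{proof}
Where \(\dist(p,x)\ge r_0\), the function \(u\) is comparable to \(\varepsilon^{-2}\), while \(|\nabla u|=O(\varepsilon^{-2})\) and \(K=O(\varepsilon^{2N-n})\). Since \(2N-n>2\), this region contributes only to the error terms. Elsewhere write \(p=\exp_x(\varepsilon z)\). Then
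\begin{gather*}
   u=1+|z|^2,\qquad\nabla u=-2z/\varepsilon,\\
   K\,dp=\gamma(z)\Bigl(1-\frac{\varepsilon^2}6\Ric(z,z)+O(\varepsilon^3|z|^3)\Bigr)dz .
\end{gather*}
The density \(\gamma\) has a finite second moment, so dominated convergence gives
\begin{equation}\label{eq:dominated}
   \int_{\varepsilon|z|<r_0}\varepsilon|z|\,(1+|z|^2)\,\gamma\,dz\longrightarrow0 .
\end{equation}
This controls the remainder in \eqref{eq:m0} and \eqref{eq:m1}, and the whole curvature correction in \eqref{eq:m2} and in the first part of \eqref{eq:m3}. The leading term in the first part of \eqref{eq:m3} vanishes because it is odd in \(z\). The second part is immediate.

For \(\theta>n/2\), set \(I_\theta=c\int_{\R^n}(1+|z|^2)^{-\theta}dz\). Integrating the divergence of \(z(1+|z|^2)^{-\theta}\) gives \(I_{\theta+1}=(1-\frac n{2\theta})I_\theta\). As \(I_N=1\), we get \(I_{N+1}=1-\frac n{2N}\) and \(I_{N-1}=(2N-2)\beta\). Hence
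\[
   \int|z|^2\gamma\,dz=I_{N-1}-I_N=n\beta,\qquad
   \int\frac{|z|^2\gamma}{1+|z|^2}\,dz=I_N-I_{N+1}=\frac n{2N}.
\]
The average of \(\Ric(z,z)\) over a sphere about the origin is \(R(x)|z|^2/n\). Extending the integrals over \(\{\varepsilon|z|<r_0\}\) to \(\R^n\) again changes only the error terms, and \eqref{eq:m0}--\eqref{eq:m2} follow.
\end{proof}

Now put
\[
   Z(p)=\varepsilon^3+\int_MK(p,x)\,d\mu_g(x),\qquad w(p,x)=Z(p)^{1/N}u(p,x).
\]
The term \(\varepsilon^3\) serves only to make \(Z(p)\) strictly larger than the integral. For \(\xi\in T_xM\), set
\begin{equation}\label{eq:G}
   G(p,x,\xi)=n-N+\frac Nw-\frac{\varepsilon^2w}{4N}\,|\nabla\log K-\xi|^2 .
\end{equation}

\begin{lemma}\label{lem:expansion}
Uniformly in \(x\) and \(\xi\),
\[
   \frac1{\beta\varepsilon^2}\int_MKG\,dp=\frac12R(x)-\frac{N-1}{2N}|\xi|^2+o(1)\,(1+|\xi|^2).
\]
\end{lemma}

\begin{proof}
Let \(\zeta=Z(p)^{1/N}\). By \eqref{eq:m0} and the symmetry of \(K\),
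\[
   \zeta=1-\frac{\beta\varepsilon^2}{6N}R(p)+o(\varepsilon^2).
\]
Since \(\nabla\log K=-N\nabla u/u\),
\[
   G=\Bigl[n-N+\frac N{\zeta u}-N\zeta\,\frac{\varepsilon^2|\nabla u|^2}{4u}\Bigr]
   -\frac{\varepsilon^2\zeta}2\langle\nabla u,\xi\rangle-\frac{\varepsilon^2\zeta u}{4N}|\xi|^2 .
\]
By \eqref{eq:m3} and \eqref{eq:m2}, the integral of the last two terms against \(K\,dp\) is
\[
   o(\varepsilon^2)|\xi|-\beta\varepsilon^2\Bigl(\frac{N-1}{2N}+o(1)\Bigr)|\xi|^2 .
\]

The quantity \(\varepsilon^2|\nabla u|^2/(4u)\) equals \(1-1/u\) where \(\dist(p,x)<r_0\). It is bounded on the remaining region, whose \(K\,dp\)-measure is \(o(\varepsilon^2)\). So we may replace it by \(1-1/u\) everywhere. The bracket then becomes
\[
   n-2N+\frac{2N}u+\frac{\beta\varepsilon^2}6R(p)+o(\varepsilon^2).
\]
We have \(\int_MK\,R(p)\,dp=R(x)+o(1)\). Together with \eqref{eq:m0} and \eqref{eq:m1}, this shows that the integral of the bracket against \(K\,dp\) is
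\[
   \frac{\varepsilon^2}6R(x)\bigl((2N-n)\beta-1+\beta\bigr)+o(\varepsilon^2)
   =\frac{\beta\varepsilon^2}2R(x)+o(\varepsilon^2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~C}

\begin{proof}[Proof of Theorem~C]
Suppose that \(R+\frac n{n-1}|h|^2-2|dh|_1\ge\sigma>0\) almost everywhere on \(U\).

\step{Step 1: Choice of the parameters.}

For \(t>1\), the map \(th\) satisfies
\[
   R+\frac n{(n-1)t}|th|^2-2|d(th)|_1\ge t\sigma-(t-1)R .
\]
The right side is at least \(\sigma/2\) when \(t\) is close to \(1\). Fix such a \(t\), replace \(h\) by \(th\), and choose \(N>n\) with \(\frac N{N-1}>\frac n{(n-1)t}\). Then there is \(\delta\in(0,1)\) such that, outside a null set \(\mathcal N\),
\begin{equation}\label{eq:strict}
   \frac12R+\frac N{2(N-1)}|h|^2-|dh|_1>5\delta\,(1+|h|^2).
\end{equation}

Fix \(\varepsilon\) so small that the error in Lemma~\ref{lem:expansion} is at most \(\frac\delta2(1+|\xi|^2)\). The integrand \(KG\) is a quadratic polynomial in \(\xi\), with coefficients continuous on the compact space \(M\times M\). We can therefore approximate the integral uniformly by a Riemann sum. This gives points \(p_1,\ldots,p_q\in M\) and weights \(\omega_i>0\) such that, for all \(x\) and \(\xi\),
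\begin{equation}\label{eq:sum}
   \sum_i\frac{\omega_i}{\beta\varepsilon^2}K(p_i,x)\,G(p_i,x,\xi)\ge\frac12R(x)-\frac{N-1}{2N}|\xi|^2-\delta\,(1+|\xi|^2).
\end{equation}

\step{Step 2: The contradiction.}

Apply Proposition~\ref{prop:transport} with the density \(\gamma\) above and with
\[
   \chi_i=\frac{\omega_i}{\beta\varepsilon}K(p_i,\cdot),\qquad a_i=\frac{\omega_i}{\beta\varepsilon}Z(p_i).
\]
We obtain a point \(x\notin\mathcal N\) and vectors \(T_i\). Everything below is evaluated at \(x\), and \(w_i=w(p_i,x)\). Identify \(T_xU\) with \(\R^n\) by an isometry that attains the maximum in \eqref{eq:trace} for the map \(dh-\sum_iT_i\otimes d\chi_i\). Then \eqref{eq:main} gives
\begin{equation}\label{eq:lower}
   |dh|_1\ge\tr dh\ge\sum_i\chi_i\Bigl[n\Bigl(\frac{\chi_i}{a_i\gamma(T_i)}\Bigr)^{1/n}+T_i\cdot\nabla\log\chi_i\Bigr].
\end{equation}
By the definitions of \(K\) and \(w\), and by Bernoulli's inequality \(n\,v^{N/n}\ge n-N+Nv\) for \(v\ge0\),
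\[
   n\Bigl(\frac{\chi_i}{a_i\gamma(T_i)}\Bigr)^{1/n}
   =\frac n\varepsilon\Bigl(\frac{1+|T_i|^2}{w_i}\Bigr)^{N/n}
   \ge\frac1\varepsilon\Bigl(n-N+\frac N{w_i}\Bigr)+\frac{N|T_i|^2}{\varepsilon w_i}.
\]
For any \(\xi\in\R^n\), completing the square gives
\[
   \frac{N|T_i|^2}{\varepsilon w_i}+T_i\cdot(\nabla\log\chi_i-\xi)\ge-\frac{\varepsilon w_i}{4N}\,|\nabla\log\chi_i-\xi|^2 .
\]
By \eqref{eq:G}, the bracket in \eqref{eq:lower} is therefore at least \(\varepsilon^{-1}G(p_i,x,\xi)+T_i\cdot\xi\). Summing over \(i\), and using \eqref{eq:sum} and \eqref{eq:mean}, we obtain
\[
   |dh|_1\ge\frac12R-\frac{N-1}{2N}|\xi|^2+\xi\cdot h-\delta\,(1+|\xi|+|\xi|^2).
\]
Take \(\xi=\frac N{N-1}h\). Since \(|\xi|\le2|h|\), this yields
\[
   |dh|_1\ge\frac12R+\frac N{2(N-1)}|h|^2-5\delta\,(1+|h|^2),
\]
which contradicts \eqref{eq:strict}.
\end{proof}

\begin{corollary}\label{cor:weighted}
If \(n\ge1\), \(\lambda\le1/n\) and \(\lambda<1\), then \(\essinf_UV_\lambda(g,f,h)\le0\).
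\end{corollary}

\begin{proof}
The case \(n=1\) is Lemma~\ref{lem:one}, and the case \(\lambda=1/n\) is Theorem~C. In the remaining cases, combine Lemma~\ref{lem:conformal} with Theorem~C for \((\widehat g,\widehat h)\). This is allowed because \(\psi\) is bounded on \(U\), so that \(\widehat h\) is properly homotopic to \(h\).
\end{proof}

\section{Cube inequality over enlargeable bases}\label{sec:cube}

\begin{proof}[Proof of Theorem~B]
If \(\lambda=1\), then \(n=1\) and \(\sigma\le R_g=0\). So assume \(\lambda<1\). We may also assume that every \(d_i\) is positive, since otherwise there is nothing to prove.

Fix numbers \(0<\ell_i<d_i\). Truncating an affine function of \(\dist_g(\cdot,B_i^-)\) gives a \((2/\ell_i)\)-Lipschitz function \(t_i:X\to I\) that equals \(\pm1\) near \(B_i^\pm\). The map \(F_Y\) is proper, and \(\partial X\subset\bigcup_i(B_i^-\cup B_i^+)\). Hence linear interpolation between \(\tau_i\) and \(t_i\) is a proper homotopy of pairs, and \((F_Y,t_1,\ldots,t_k)\) has the same degree as \(F\).

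Suppose that \(r\ge1\), and let \(L>0\) be a Lipschitz constant for \(F_Y\). Given \(\varepsilon>0\), choose a cover \(\widehat Y\to Y\) and an \(\varepsilon\)-Lipschitz map \(\Phi:\widehat Y\to S^r\) of nonzero degree that equals a point \(o\) off a compact set. Pull the cover back to \(\widehat X=X\times_Y\widehat Y\), lift \(g\), \(f\) and the \(t_i\), and let \(\widehat F_Y:\widehat X\to\widehat Y\) be the projection. The lifted map to \(\widehat Y\times I^k\) is proper and has degree \(\deg F\). Define
\[
   U=\bigl\{x\in\widehat X:\ \Phi(\widehat F_Y(x))\ne o\ \text{ and }\ |t_i(x)|<1\text{ for all }i\bigr\}.
\]
This open set has compact closure in the interior of \(\widehat X\). The map
\[
   (\Phi\circ\widehat F_Y,t_1,\ldots,t_k):U\to(S^r\setminus\{o\})\times(-1,1)^k
\]
is proper, with degree \(\deg\Phi\cdot\deg F\ne0\).

Let \(\Pi:S^r\setminus\{o\}\to\R^r\) be the stereographic projection, which is conformal with factor \((1+|\Pi|^2)/2\). Put \(\eta=r\varepsilon L\) and
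\[
   h_0=(1-\lambda)\,\eta\;\Pi\circ\Phi\circ\widehat F_Y,\qquad
   h_i=\frac{2\pi(1-\lambda)}{\ell_i}\tan\frac{\pi t_i}2\quad(1\le i\le k).
\]
If \(r=0\), take \(\widehat X=X\) and \(\eta=0\), and omit \(h_0\) and the factor \(S^r\setminus\{o\}\). In either case \(h=(h_0,h_1,\ldots,h_k):U\to\R^n\) is proper and locally Lipschitz, and it has nonzero degree. Almost everywhere on \(U\),
\[
   2|dh_0|_1\le(1-\lambda)\eta^2+\frac{|h_0|^2}{1-\lambda},\qquad
   2|dh_i|\le\frac{4\pi^2(1-\lambda)}{\ell_i^2}+\frac{h_i^2}{1-\lambda}.
\]
Since \(|dh|_1\le|dh_0|_1+\sum_{i\ge1}|dh_i|\), it follows that
\[
   V_\lambda(g,f,h)\ge\sigma-(1-\lambda)\Bigl(\eta^2+4\pi^2\sum_{i=1}^k\ell_i^{-2}\Bigr).
\]
By Corollary~\ref{cor:weighted}, the constant on the right is nonpositive. Let \(\varepsilon\downarrow0\) and \(\ell_i\uparrow d_i\).
\end{proof}

\begin{proof}[Proof of Theorem~A]
A flat torus is enlargeable, as one sees by rescaling a degree-one map \(\R^n\to S^n\) that is constant off a ball. A continuous map from a closed manifold to \(\mathbb T^n\) is homotopic to a smooth one, and the latter is Lipschitz. Theorem~B with \(Y=\mathbb T^n\), \(k=0\), \(\lambda=0\) and \(f=0\) now gives \(\min R_g\le0\).
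\end{proof}

The obstruction for a closed enlargeable manifold \(Y\) follows in the same way, with \(X=Y\) and \(F\) the identity.

\begin{thebibliography}{99}

\bibitem{Aubin} T.~Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. \textbf{55} (1976), 269--296.

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{Bi} Y.~Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.

\bibitem{BHHSZ} Y.~Bi, T.~Hao, S.~He, Y.~Shi and J.~Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.

\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

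\bibitem{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{Brenier} Y.~Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{CS} S.~Cecchini and T.~Schick, \emph{Enlargeable metrics on nonspin manifolds}, Proc. Amer. Math. Soc. \textbf{149} (2021), 2199--2211.

\bibitem{CNV} D.~Cordero-Erausquin, B.~Nazaret and C.~Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. \textbf{182} (2004), 307--332.

\bibitem{EG} L.~C. Evans and R.~F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{Gangbo} W.~Gangbo, \emph{An elementary proof of the polar factorization of vector-valued functions}, Arch. Rational Mech. Anal. \textbf{128} (1994), 381--399.

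\bibitem{MS} M.~Gromov, \emph{Isoperimetric inequalities in Riemannian manifolds}, appendix to V.~D. Milman and G.~Schechtman, Asymptotic theory of finite dimensional normed spaces, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{Gromov18} M.~Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{Gromov19} M.~Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{GL} M.~Gromov and H.~B. Lawson, Jr., \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. (2) \textbf{111} (1980), 209--230.

\bibitem{Guth} L.~Guth, \emph{Metaphors in systolic geometry}, arXiv:1003.4247.

\bibitem{HSY} S.~He, Y.~Shi and H.~Yu, \emph{Singularity removal rigidity theorems for minimal hypersurfaces in manifolds with nonnegative scalar curvature}, arXiv:2602.23705.

\bibitem{Knothe} H.~Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. \textbf{4} (1957), 39--52.

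\bibitem{Lohkamp99} J.~Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. \textbf{313} (1999), 385--407.

\bibitem{Lohkamp23} J.~Lohkamp, \emph{The secret hyperbolic life of positive scalar curvature}, Perspectives in scalar curvature, vol.~1, World Scientific, 2023, 611--642.

\bibitem{McCann} R.~J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{OAIwidth} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{OAIiness} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{SY79} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem{SY22} R.~Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surveys in Differential Geometry, vol.~24, International Press, 2022, 441--480.

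\bibitem{Villani} C.~Villani, \emph{Optimal transport: old and new}, Grundlehren Math. Wiss. 338, Springer, 2009.

\bibitem{WWXZ} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{WXY} J.~Wang, Z.~Xie and G.~Yu, \emph{A proof of Gromov's cube inequality on scalar curvature}, J. Differential Geom. \textbf{128} (2024).

\end{thebibliography}

\end{document}
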